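\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\newcommand{\ru}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the anti-pluricanonical maps of weak $\bQ$-Fano threefolds}
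\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective $3$-fold with canonical singularities and with $-K_X$ nef and big. We prove that the anti-$m$-canonical map $\varphi_{-m}$ is birational for all $m\geq 21$, unless the anti-canonical model of $X$ belongs to one of five families of weighted hypersurfaces. For these families the exact thresholds are $22$, $24$, $25$, $27$ and $33$. The number $21$ is optimal. We also prove that $|-mK_X|$ is not composed with a pencil for $m\geq 16$, and for $m\geq 9$ if $|-K_X|\neq\emptyset$. The bound $9$ is optimal.
\end{abstract}

\maketitle

\section{\bf Introduction}

The ground field is $\bC$, and our terminology is that of \cite{KM}.

In this paper a {\it weak $\bQ$-Fano $3$-fold} is a projective $3$-fold $X$ with canonical singularities such that $-K_X$ is nef and big. Its {\it anti-canonical ring} is $R=\bigoplus_{m\geq 0}H^0(X,-mK_X)$, and $\varphi_{-m}$ denotes the rational map given by $|-mK_X|$. Chen and Jiang \cite[Problem 1.1]{CJ} asked for the least $c$ such that $\varphi_{-m}$ is birational onto its image for all $m\geq c$ and all $X$. We study a finer question.

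\begin{prob}\label{prob}
Given $m$, for which weak $\bQ$-Fano $3$-folds does $\varphi_{-m}$ fail to be birational?
\end{prob}

The known examples with large $m$ are double covers.

\begin{example}[{\cite[List 16.6, No.91--No.95]{IF}}]\label{five}
Consider the weighted hypersurfaces
\begin{gather*}
X_{44}\subset\bP(1,4,5,13,22),\quad X_{48}\subset\bP(1,3,5,16,24),\quad X_{50}\subset\bP(1,7,8,10,25),\\
X_{54}\subset\bP(1,4,5,18,27),\quad X_{66}\subset\bP(1,5,6,22,33).
\end{gather*}
Each has the form $X_{2e}\subset\bP(1,d_1,d_2,d_3,e)$ with $-K=\OO(1)$. The map $\varphi_{-m}$ is generically finite exactly for $m\geq d_3$, and birational exactly for $m\geq e$.
\end{example}

M.~Chen \cite{C} bounded $c$ in terms of the Gorenstein index. Chen and Jiang \cite{CJ} proved birationality for $m\geq 97$, and for $m\geq 39$ if $X$ is $\bQ$-factorial terminal of Picard number one. In \cite{CJ2} they reached $m\geq 52$ on a suitable birational model of $X$, and Jiang and Zou \cite{JZ} reached $m\geq 59$ on $X$ itself.

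We solve Problem \ref{prob} for every $m\geq 21$. Say that $X$ is {\it of type $X_{2e}$} if $R$ is the homogeneous coordinate ring of a hypersurface, not necessarily quasi-smooth, with the degree and the weights of $X_{2e}$ in Example \ref{five}.

\begin{thm}\label{main}
Let $X$ be a weak $\bQ$-Fano $3$-fold and let $m\geq 21$. Then $\varphi_{-m}$ fails to be birational onto its image if and only if $X$ is of type $X_{2e}$ with $e\in\{22,24,25,27,33\}$ and $m<e$.
\end{thm}

The statement is false for $m=20$, since $\varphi_{-20}$ is not birational on $X_{42}\subset\bP(1,1,6,14,21)$ \cite[List 16.6, No.88]{IF}. Theorem \ref{main} gives $c=33$, and it also determines the extremal $3$-folds and the gap below them.

\begin{cor}\label{cor}
Let $X$ be a weak $\bQ$-Fano $3$-fold.
\begin{itemize}
\item[(i)] If $X$ is not of type $X_{66}$, then $\varphi_{-m}$ is birational for all $m\geq 27$.
\item[(ii)] The map $\varphi_{-m}$ is generically finite for all $m\geq 22$.
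\end{itemize}
Both bounds are optimal.
\end{cor}

As in \cite{CJ}, one first has to know when $|-mK_X|$ is composed with a pencil. By \cite{CJ} this does not happen for $m\geq 71$, and \cite{JZ} lowers this to $59$. The much smaller bounds obtained in \cite{CJ} for Picard number one depend on an irreducibility argument of Alexeev, which is not available in general. We prove the following.

\begin{thm}\label{nonpencil}
Let $X$ be a weak $\bQ$-Fano $3$-fold. Then $\dim\overline{\varphi_{-m}(X)}>1$ for all $m\geq 16$. If $h^0(X,-K_X)>0$, then this holds for all $m\geq 9$.
\end{thm}

\begin{remark}
The bound $9$ is optimal, because $h^0(-8K)=2$ on $X_{24,30}\subset\bP(1,8,9,10,12,15)$ \cite[List 16.7, No.85]{IF}. We do not expect $16$ to be optimal. The best bound for $3$-folds with $h^0(-K_X)=0$ is not determined here.
\end{remark}

Section \ref{prelim} collects numerical facts, mostly from the theory of baskets of J.~A.~Chen and M.~Chen \cite{CC}. In Section \ref{pencils} we prove Theorem \ref{nonpencil}. We differentiate the pencil and find that either the first anti-plurigenera are very restricted, or the members of the pencil have big anti-canonical class. Section \ref{nine} determines the anti-canonical rings for nine baskets. For three of them this was done by Jiang \cite{J} in the $\bQ$-factorial terminal case of Picard number one. In Section \ref{birat} we prove Theorem \ref{main}. We restrict to a surface and then to a curve, following \cite{C,CJ}, and we bring in the volume through a variant of the Okounkov body \cite{LM}.

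\section{\bf Preliminaries}\label{prelim}

\subsection{The anti-canonical ring}
A $\bQ$-factorial terminalization does not change $R$. So {\it from now on $X$ is $\bQ$-factorial and terminal}. We write
$$L=-K_X,\qquad v=L^3,\qquad R_m=H^0(X,mL),\qquad P_m=\dim R_m,$$
so that $P_m$ is the number usually written $P_{-m}$. Pull-backs of $L$ to other $3$-folds are again denoted by $L$. Let $r_X$ be the Cartier index of $L$. As $X$ has isolated singularities, $r_X(L^2\cdot D)\in\bZ$ for every Weil divisor $D$ (cf. \cite[Lemma 4.1]{CJ}).

The morphism $X\to V=\Proj R$ is crepant and birational, and $r_XK_V$ is Cartier. Kawamata--Viehweg vanishing and Serre duality give $H^i(V,jK_V)=0$ for $i=1,2$ and all $j$. Hence $R$ is Gorenstein, with $\omega_R\cong R(-1)$.

\subsection{Baskets}
Let $B$ be Reid's basket of $X$. It consists of coprime pairs $(b,r)$ with $0<b\leq r/2$. The pair $(b,r)$ stands for a point $\frac1r(\alpha,-\alpha,1)$, where $0<\alpha\leq r/2$ and $\alpha b\equiv\pm1\bmod r$. At such a point, local sections of $kL$ are functions of weight $k$. Denoting residues modulo $r$ by a bar, we have \cite{YPG,KMMT}
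\begin{gather}
P_m-P_{m-1}=2+\frac{m^2v}{2}-\sum_{B}\frac{\overline{mb}\,(r-\overline{mb})}{2r}\qquad(m\geq1),\label{RR}\\
\sum_B\Big(r-\frac1r\Big)\leq 24.\label{24}
\end{gather}

We recall the formulae of \cite[Section 2]{CC}. A pair with $b\geq2$ can be written uniquely as $(i+j,\,is+j(s+1))$ with $i,j\geq1$ and $s\geq 2$. Replacing each such pair by $i\times(1,s)$ and $j\times(1,s+1)$ gives the {\it initial basket}
$$B^{(0)}=\{n_2\times(1,2),\ n_3\times(1,3),\ (1,s_1),\dots,(1,s_l)\},\qquad 4\leq s_1\leq\dots\leq s_l.$$
Call $\frac{ij}{s(s+1)r}$ the {\it gain} of the pair. Then
\begin{equation}\label{gain}
v=v^{(0)}+(\text{sum of the gains}),\qquad v^{(0)}=2P_1-6+\sum_{(1,s)\in B^{(0)}}\Big(1-\frac1s\Big).
\end{equation}
Let $\epsilon_5$ be the sum of $\min\{i,j\}$ over the pairs with $s=2$, and let $\sigma_k=\#\{i\mid s_i\geq k\}$. Then
\begin{equation}\label{CC}
\begin{aligned}
n_2&=5-6P_1+4P_2-P_3,& \epsilon_5+\sigma_5&=2+P_2-2P_4+P_5,\\
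n_3&=4-2P_1-2P_2+3P_3-P_4,\quad& \sigma_5+\sigma_6&=3P_1+P_2-P_3-P_4-P_5+P_6,\\
l&=1+3P_1-P_2-2P_3+P_4.
\end{aligned}
\end{equation}

\begin{thm}[{\cite[Theorems 1.1, 3.5 and the proofs of 3.10, 4.4]{CC}, \cite[Appendix]{C}}]\label{known}\

\begin{itemize}
\item[(i)] $P_8\geq2$, and $P_m>0$ for all $m\geq6$.
\item[(ii)] If $P_1=0<P_2$, then $P_6\geq2$ and $v\geq\frac1{70}$. If also $P_4\geq2$, then $v\geq\frac1{30}$.
\item[(iii)] If $P_2=0$, then $B$ is one of $23$ baskets. No.1--No.6 are listed in Table \ref{T1}. No.7--No.23 have $P_3,P_4,P_5>0$, $P_6\geq3$ and $v\geq\frac1{30}$. Each of the latter contains at most one pair with $r\geq6$, which is one of $(2,7)$, $(3,7)$, $(3,8)$, $(4,9)$, $(3,10)$, $(4,11)$, $(5,13)$, $(5,14)$.
\end{itemize}
\end{thm}

\begin{table}[ht]
\caption{The anti-plurigenera are computed from \eqref{RR}.}\label{T1}
{\small$\begin{array}{ll|c|cccccccc}
\text{No.}&B&1/v&P_4&P_5&P_6&P_7&P_8&P_{10}&P_{12}&P_{17}\\ \hline
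1&2\times(1,2),3\times(2,5),(1,3),(1,4)&60&0&1&1&1&2&4&6&15\\
2&5\times(1,2),2\times(1,3),(2,7),(1,4)&84&1&0&1&1&2&3&5&11\\
3&5\times(1,2),2\times(1,3),(3,11)&66&1&0&1&1&2&3&6&13\\
4&5\times(1,2),(1,3),(3,10),(1,4)&60&1&0&1&1&2&4&6&15\\
5&5\times(1,2),(1,3),2\times(2,7)&42&1&0&1&2&3&5&8&21\\
6&4\times(1,2),(2,5),2\times(1,3),2\times(1,4)&30&1&1&2&2&4&7&12&30
\end{array}$}
\end{table}

Put $B_*=\{9\times(1,2),(1,3),(1,7)\}$. If $P_1=0$ and $B=B_*$, then $P_2=P_4=1$ and $P_8=4$.

\begin{lem}\label{classb}
Assume that $P_1=P_3=0<P_2$. Then $P_2=1$, and $P_5>0$ unless $B=B_*$. The pairs of $B$ with $r\geq 6$ are at most one of $(1,6)$, $(1,7)$, $(2,9)$ and at most one pair $(b,2b+1)$ with $3\leq b\leq6$. If $(1,r)\in B$ with $r\geq 6$, then $v\geq\frac1{r(r-1)}$.
\end{lem}

\begin{proof}
From $n_3\geq0$ and $P_4\geq P_2$ we get $P_2=1$. So $B^{(0)}=\{9\times(1,2),(1,s),(1,t)\}$ with $3\leq s\leq t$ and $t\geq4$, and $v^{(0)}=\frac12-\frac1s-\frac1t$. If $(s,t)=(3,4)$, the total gain is less than $\frac1{12}$, so $v<0$. Inequality \eqref{24} now gives $s+t\leq10$ and $b\leq6$. If $t=7$, then $v\geq v^{(0)}=\frac1{42}$. If $t=6$, then $v>0$ forces $v\geq\frac1{30}$. Finally, if $P_5=0$, then \eqref{CC} gives $P_4=1$, $s=3$ and $\epsilon_5=0$. Thus $B=B^{(0)}$, and $v>0$ gives $t=7$.
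\end{proof}

\subsection{A lower bound for anti-plurigenera}

\begin{lem}\label{fourier}
Let $k\geq9$ and $c_k=0.22(2k+1)$. Then $P_k\geq\frac1{12}k(k+1)(2k+1)v-e_k$, where one may take $e_k=c_k$ in general, and $e_k=1+\frac{c_k^2}{2c_k+2}$ if $P_1\leq1$.
\end{lem}

\begin{proof}
We have $\overline n(r-\overline n)=\sum_{i=1}^{r-1}\sin^2(\pi in/r)/\sin^2(\pi i/r)$ and $\sum_{i=1}^{r-1}1/\sin^2(\pi i/r)=(r^2-1)/3$. So by \eqref{RR} and \eqref{24} there is a probability measure $\mu$ on $[0,\pi/2]$ with $P_j-P_{j-1}=j^2v/2+2\int\cos(2j\phi)\,d\mu$ for all $j\geq1$. Summation gives
$$P_k=\frac{k(k+1)(2k+1)}{12}v+\int D_k\,d\mu,\qquad D_k(\phi)=\frac{\sin(2k+1)\phi}{\sin\phi}.$$
If $\sin\phi\leq1/c_k<0.24$, then $\phi\leq1.01\sin\phi$. Since $\sin t\geq-0.2173\,t$ for $t\geq0$, we get $-D_k\leq c_k$ in this range. Hence, for all $\phi$,
$$-D_k\leq\min\Big\{c_k,\frac1{\sin\phi}\Big\}\leq1+\frac{c_k^2}{c_k+1}\cos^2\phi.$$
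As $D_1=4\cos^2\phi-1$, the condition $P_1\leq1$ implies $\int\cos^2\phi\,d\mu\leq\frac12$.
\end{proof}

\section{\bf How long can $|-mK_X|$ stay composed with a pencil?}\label{pencils}

\subsection{Special pencils}
A {\it pencil} is a dominant rational map $f\colon X\dashrightarrow\bP^1$ with irreducible general fiber. Let $F_p$ be its member over $p\in\bP^1$, and let $S,S'$ be general members. Put
$$\omega=\sup\{t\mid L-tS\text{ is pseudo-effective}\},\qquad\text{so that}\qquad v\geq\omega\,(L^2\cdot S).$$

Call an integer $j>0$ {\it vertical} if $P_j>0$ and all ratios of nonzero elements of $R_j$ lie in $\bC(f)$. In that case $P_j\leq1+j\omega$. Since $h^1(\OO_X)=0$, an integer $m\geq6$ with $\dim\overline{\varphi_{-m}(X)}\leq1$ is vertical for some pencil.

Let $x_j$ denote a nonzero element of $R_j$. For a nonzero rational section $y$ of a multiple of $L$, let $[y]$ be its class modulo $\bC(f)^*$. As $\bC(f)$ is algebraically closed in $\bC(X)$, an equality $[y]^n=[y']^n$ implies $[y]=[y']$. We shall often use the following observation: {\it if $i+j$ is vertical and $P_i,P_j>0$, then $i$ and $j$ are vertical and $[x_{i+j}]=[x_i][x_j]$.}

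A nonzero rational section $y$ of $dL$, $d\geq1$, is {\it admissible of degree $d$} if its poles are components of members of the pencil. For such $y$, let $t_p$ be the largest number such that $\dv(y)-t_pF_p$ is effective along $F_p$, and put $\Delta_y=\sum t_p\,p$. Multiplying $y^i$ by elements of $\bC(f)$, we see that
\begin{equation}\label{floor}
P_{id}\geq1+\deg\rd{i\Delta_y},\quad\text{with equality if $id$ is vertical and $[x_{id}]=[y]^i$.}
\end{equation}

\begin{definition}
The pencil is {\it special} if $\deg\ru{\Delta_y}>d$ for some $d\geq 1$ and some admissible $y$ of degree $d$.
\end{definition}

Let $T$ be the minimal resolution of the normalization $S^\nu$ of $S$. Let $N$ and $Z$ be the pull-backs of $L$ and $S'$ to $T$. Then
\begin{equation}\label{adj}
K_T+N\quad\text{and}\quad Z-N-K_T\quad\text{are $\bQ$-linearly equivalent to effective divisors.}
\end{equation}
For the first, take a resolution $\pi\colon Y\to X$ of the pencil, restrict $K_Y-\pi^*K_X\geq0$ to a general fiber, and push forward to $T$. The second is adjunction for $K_X+S$. The next lemma is in the spirit of the log leaves of Araujo and Druel \cite{AD}.

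\begin{lem}\label{big}
If the pencil is special, then $-K_T$ is big.
\end{lem}

\begin{proof}
Let $n=\deg\ru{\Delta_y}\geq d+1$ and $S'=F_{p'}$. Take a rational $1$-form $\eta$ on $\bP^1$ with divisor $(n-2)p'-\ru{\Delta_y}$. Along a component of $F_p$ of multiplicity $e$, the form $f^*\eta$ has a pole of order at most $e(\ru{t_p}-1)+1\leq\ru{et_p}$, while $y$ has order at least $\ru{et_p}$. So on the smooth locus of $X$ the product $\Pi=y\,f^*\eta$ is a regular section of
$$\Omega^1_X\big(dL-(n-2)S'\big)\cong\textstyle\bigwedge^2T_X\big((d-1)L-(n-2)S'\big).$$
As a twisted bivector field, $\Pi$ is tangent to the members of the pencil. Away from $S\cap S'$ the surface $S$ is smooth, and there $\Pi$ restricts to a nonzero regular section of $-K_S+(d-1)L-(n-2)S'$.

We claim that this section vanishes along each curve $G\subset S^\nu$ lying over a base curve $\Gamma$. Near a general point of $\Gamma$, trivialize the twist and take coordinates $z_1,z_2,w$ with $\Gamma=\{z_1=z_2=0\}$. The vector field $\xi=\Pi(dw,\cdot)$ preserves the members of the pencil, hence $\Gamma$, and $\xi(w)=0$. So $\xi$ vanishes on $\Gamma$. At a general point of $G$ take coordinates $(t,w)$ with $G=\{t=0\}$, and write $\Pi=\psi\,\partial_w\wedge\partial_t$, so that $\xi=\psi\,\partial_t$. Choose $i$ such that $\ord_Gz_i$ is minimal. Since $\xi(z_i)\in(z_1,z_2)$, we have $\ord_G\psi+\ord_Gz_i-1\geq\ord_Gz_i$. This proves the claim.

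On the minimal resolution, $-K_T$ exceeds the numerical pull-back of $-K_{S^\nu}$ by an effective divisor. Therefore $-K_T+(d-1)N-(n-2+\varepsilon)Z$ is pseudo-effective for some $\varepsilon>0$. Adding $(d-1+\varepsilon)(Z-N-K_T)$, we find that $-(d+\varepsilon)K_T-\varepsilon N-(n-d-1)Z$ is pseudo-effective. As $N$ is big, so is $-K_T$.
\end{proof}

\begin{lem}\label{surface}
Let $T$ be a smooth projective surface with $-K_T$ big, and let $N$ be a nef $\bQ$-divisor with $K_T+N$ pseudo-effective. Let $M\not\equiv0$ be a nef integral divisor. Then $N\cdot M\geq1$. If $nN-M$ is pseudo-effective and $n\geq2$, then $N^2\geq2(n-1)/n^2$.
\end{lem}

\begin{proof}
We have $N\cdot M\geq-K_T\cdot M\geq1$. Choose a nef integral divisor $H\not\equiv0$ for which $z=N\cdot H$ is minimal. Then $z\geq1$ and $N^2\geq z/n$. So we may assume $z<2-2/n$, and it suffices to prove
\begin{equation}\label{z}
N^2\geq z-z^2/2.
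\end{equation}
Now $-K_T\cdot H=1$, so $H^2$ is odd and $H$ is big. Contract $H$-trivial $(-1)$-curves as long as possible. We get $T\to T_1$, and $H$ is the pull-back of a divisor $H_1$. Let $N_1$ be the image of $N$.

Suppose that $K_{T_1}+H_1$ is not nef. Then it is negative on a $K$-negative extremal ray, which is not spanned by a $(-1)$-curve. Also $T_1\neq\bP^2$, as $K_{T_1}\cdot H_1=-1$. So $T_1$ is a $\bP^1$-bundle, with invariant $e$ say, and its fiber $F$ has $H_1\cdot F=1$. Since $H_1^2$ is odd, so is $e$. If $e<0$, then $K_{T_1}^2\leq0$ and every big divisor is ample, which is impossible. If $e>0$, then $H_1-F$ is pseudo-effective, and $z\geq N_1\cdot F\geq2$, a contradiction.

Thus $K_{T_1}+H_1$ is nef. It has $N_1$-degree less than $z$, so it is numerically trivial. Hence $T_1$ is a weak del Pezzo surface of degree $1$. Write $K_T=-H+\sum e_i$ and $N=N_1-\sum m_ie_i$, where the $e_i$ are the total exceptional curves of $T\to T_1$. Then
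$$m_i\geq 0,\qquad \sum m_i=z+N\cdot K_T\leq z,\qquad N_1^2\geq N_1\cdot H_1=z.$$
So \eqref{z} follows once $m_i\leq z/2$ for all $i$. It is enough to check this when $e_i$ comes from the blow-up $T_2\to T_1$ of a point $x\in T_1$. Take $G\in|H_1|$ through $x$.

If $G$ is singular at $x$, then $H-2e_i$ is effective, so $2m_i\leq z$. If $x$ lies on a $(-2)$-curve $\Theta$, then $m_i\leq N_1\cdot\Theta$. The divisor $D=2H_1-\Theta-e_i$ on $T_2$ has $D^2=-K_{T_2}\cdot D=1$, so $h^0(D)\geq2$. Its moving part is nef, whence $z\leq N\cdot D\leq2z-2m_i$. In the remaining case $G-e_i\in|-K_{T_2}|$ has degree zero on each of its components. Then $-K_{T_2}$ is not big, a contradiction.
\end{proof}

\begin{thm}\label{special}
If the pencil is special, $m\geq9$ and $P_m\geq3$, then $m$ is not vertical.
\end{thm}

\begin{proof}
Otherwise there is a vertical $k\geq m$ such that $k+1$ is not vertical. The restriction of $|(k+1)L|$ to $T$ has a nonzero moving part. By Lemmas \ref{big} and \ref{surface}, $L^2\cdot S\geq2k/(k+1)^2$. Put $u=k\omega\geq P_m-1\geq2$. Then $v\geq2u/(k+1)^2$ and $P_k\leq u+1$. Lemma \ref{fourier} gives
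$$\kappa u\leq1+e_k,\qquad\text{where}\quad\kappa=\frac{k(2k+1)}{6(k+1)}-1\geq1.85+0.3(k-9).$$
If $P_1\leq1$, then $1+e_k<3.69+0.22(k-9)<2\kappa$. If $P_1\geq2$, then $u\geq k$ and $1+e_k<k$. Both are contradictions.
\end{proof}

\subsection{Weak $\bQ$-Fano $3$-folds with $h^0(-K)>0$}
For $M\geq1$ consider the condition
\begin{equation}\tag{$\mathrm L_M$}
\text{there is $\theta\in[0,1]$ with $P_j=1+\rd{j\theta}$ for $1\leq j\leq M$.}
\end{equation}

\begin{lem}\label{linear}
If $P_1>0$ and $M$ is vertical for a non-special pencil, then $(\mathrm L_M)$ holds.
\end{lem}

\begin{proof}
All $j\leq M$ are vertical. The divisor $\Delta_{x_1}$ is effective with $\deg\ru{\Delta_{x_1}}\leq1$, so it has the form $\theta p$. Apply \eqref{floor}.
\end{proof}

Assume $(\mathrm L_4)$. The values $(P_1,\dots,P_4)=(1,2,3,3)$ give $l<0$. By \eqref{CC}, the other possibilities are as follows.
$${\small\begin{array}{c|c|c|c|c|c}
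\text{Type}&(P_1,\dots,P_4)&(n_2,n_3,l)&v^{(0)}+\sum1/s_i&\epsilon_5+\sigma_5&\sigma_5+\sigma_6\\ \hline
\rm I&(2,3,4,5)&(1,1,1)&1/6&P_5-5&P_6-P_5\\
\rm II&(1,2,2,3)&(5,1,1)&1/6&P_5-2&P_6-P_5\\
\rm III&(1,1,2,2)&(1,4,1)&1/6&P_5-1&P_6-P_5\\
\rm IV&(1,1,1,2)&(2,1,3)&2/3&P_5-1&P_6-P_5+1\\
\rm V&(1,1,1,1)&(2,2,2)&1/3&P_5+1&P_6-P_5+2\\
\rm VI&(1,2,3,4)&(4,3,0)&0&P_5-4&P_6-P_5-2
\end{array}}$$

\begin{prop}\label{L6}
If $(\mathrm L_6)$ holds, then $B$ is in Table \ref{T2}. Condition $(\mathrm L_9)$ never holds.
\end{prop}

\begin{table}[ht]
\caption{Here $t_0\leq t\leq 11$. A star marks a basket treated in Section \ref{nine}.}\label{T2}
{\small$\begin{array}{l|c|c|c}
B&v+1/t&t_0&1/v\text{ for }t=t_0\\ \hline
2\times(1,2),2\times(1,3),(1,5),(1,t)&2/15&8&120^*\\
(1,2),(2,5),(1,3),(1,4),(1,t)&7/60&9&180^*\\
(1,2),(3,8),(1,4),(1,t)&1/8&9&72\\
(1,2),(2,5),(2,7),(1,t)&9/70&8&280^*\\
(3,7),(1,3),(1,4),(1,t)&11/84&8&168^*\\
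(3,7),(2,7),(1,t)&1/7&8&56\\
2\times(2,5),(1,4),(1,t)&3/20&7&140^*
\end{array}$}
\end{table}

\begin{proof}
Type VI is impossible, since $P_6\leq P_5+1$. In Types I--IV, condition $(\mathrm L_6)$ gives $(\epsilon_5+\sigma_5,\sigma_5+\sigma_6)=(2,0)$ or $(1,1)$. The first contradicts $\epsilon_5\leq\min\{n_2,n_3\}=1$. The second gives $\epsilon_5=0$ and $v^{(0)}=-\frac1{30}$. The total gain is then at most $\frac1{84}+\frac1{180}$, so $v<0$.

In Type V we have $(P_5,P_6)=(1,1)$, $(2,2)$ or $(1,2)$. If $(s_1,s_2)=(5,5)$, then $v\leq-\frac1{15}+\frac2{30}=0$. So $t=s_2\geq6$, and either $s_1=5$ and $\epsilon_5=0$, or $s_1=4$ and $\epsilon_5\geq1$. In the first case $t=6$ gives $v\leq-\frac1{30}+\frac1{330}$, so $t\geq 7$ and $B=B^{(0)}$. The second case gives the last six rows of the table. The bounds on $t$ come from $v>0$ and \eqref{24}.

By \eqref{RR}, we have $P_5=1$ and $P_9\geq3$ in the first six rows, and $P_4=1$ and $P_7\geq3$ in the last row. Both contradict $(\mathrm L_9)$.
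\end{proof}

The following list is needed in Section \ref{birat}.

\begin{prop}\label{small}
Assume that $P_1=1$, that $v<\frac1{58}$, and that either $(\mathrm L_4)$ holds or $P_3=1$. Then $B$ is in Table \ref{T2} or in Table \ref{T3}.
\end{prop}

\begin{table}[ht]
\caption{A star marks a basket treated in Section \ref{nine}.}\label{T3}
{\small$\begin{array}{l|c||l|c}
B&1/v&B&1/v\\ \hline
3\times(1,2),(3,7),(1,5)&70&2\times(1,2),(2,7),(1,4),(1,6)&84\\
(3,8),2\times(1,3),(1,5)&120^*&2\times(1,2),(3,11),(1,6)&66\\
(4,11),(1,3),(1,5)&165/2&2\times(1,2),(1,3),(1,4),2\times(1,5)&60\\
(5,14),(1,5)&70&(1,2),(2,5),(1,3),(2,11)&330^*\\
(1,2),(2,5),(1,4),(2,9)&180^*&(1,2),(3,8),(1,5),(1,6)&120\\
(1,2),(2,5),(3,13)&130^*&(1,2),(3,8),(2,11)&88\\
(3,7),2\times(1,4),(1,5)&70&(3,7),(1,3),(1,5),(1,6)&70
\end{array}$}
\end{table}

\begin{proof}
We use \eqref{gain} and $v>0$. If $P_3=1$ and $(\mathrm L_4)$ fails, then $P_4=3$ and $(n_2,n_3,l)=(2,0,4)$, so $v\geq\frac1{20}$. In Type VI we have $v\geq\frac1{30}$.

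{\it Types II and III.} If $s_1=4$, the total gain is less than $\frac1{12}=-v^{(0)}$. If $s_1\geq6$, then $v\geq\frac1{42}$. If $s_1=5$, then $v+\frac1{30}$ is the gain of a single pair, and we get the first four baskets on the left.

{\it Type IV.} For $(s_i)=(4,4,4)$ we have $v\leq-\frac1{12}+\frac1{21}$. For $(4,4,5)$ we have $v^{(0)}=-\frac1{30}$, so $B$ contains $(2,5)$ or $(3,7)$, and possibly $(2,9)$ or $(3,13)$. This gives the other three baskets on the left. For $(4,4,6)$ and $(4,5,5)$ we have $v^{(0)}=0$ and $\frac1{60}$, and we get the first three baskets on the right. In all other cases $v^{(0)}\geq\frac1{42}$.

{\it Type V.} If $s_2\leq5$, then $v\leq0$. If $s_1=4$ and $s_2\geq6$, then $\epsilon_5=P_5\geq1$, and $B$ is in Table \ref{T2}. If $s_1=5$ and $s_2\geq7$, then $B=B^{(0)}$ is in Table \ref{T2} or $v\geq\frac1{42}$. If $s_1\geq6$, then $v\geq\frac1{42}$. For $(s_i)=(5,6)$ we have $v=-\frac1{30}+\gamma+\gamma'$ with $\gamma\in\{0,\frac1{30},\frac1{24},\frac1{21},\frac1{15}\}$ and $\gamma'\in\{0,\frac1{330}\}$. This gives the last four baskets.
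\end{proof}

\subsection{Weak $\bQ$-Fano $3$-folds with $h^0(-K)=0$}

\begin{lem}\label{degree}
If $B$ is one of No.1--No.4 or No.6, then every pencil satisfies $L^2\cdot S\geq2/r_X$.
\end{lem}

\begin{proof}
Suppose that $N^2=L^2\cdot S=1/r_X$. Let $\overline T$ be the normalization of the image of $S$ in $V$. Then $N$ comes from an ample $\bQ$-Cartier Weil divisor on $\overline T$, again written $N$. The number $N\cdot Z=L\cdot S\cdot S'$ is a non-negative multiple of $1/r_X$. By the Hodge index theorem it is at most $1/(r_X^2v)$.

If $N\cdot Z=0$, then \eqref{adj} shows that $K_T+N$ is equivalent to an effective divisor contracted on $\overline T$. So $\overline T$ has Du Val singularities and $N^2=K_{\overline T}^2\in\bZ$, which is absurd.

Hence $N\cdot Z=1/r_X=v$, and $B$ is not No.6. The cycle $S\cdot S'$ has exactly one component that is not contracted on $V$, and its multiplicity is one. Let $\Gamma\subset\overline T$ be the corresponding curve. Then $K_{\overline T}\equiv\Gamma-N$ and $N\cdot\Gamma=v$, and $\Gamma^2\leq v$ by the Hodge index theorem. Thus $(K_{\overline T}+\Gamma)\cdot\Gamma\leq v$.

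Pull $L$ back to a $\bQ$-divisor on the normalization of $\Gamma$, and let $n_p$ be its denominator at a point $p$. At $p$, either $(\overline T,\Gamma)$ is plt, and $\overline T$ is a cyclic quotient of order divisible by $n_p$, or the different has coefficient at least $1$ \cite[Sections 3.3 and 4.1]{Ko}. So
$$v\geq(K_{\overline T}+\Gamma)\cdot\Gamma\geq-2+\sum_p(1-1/n_p).$$
Each $n_p$ divides an index occurring in $B$, and their least common multiple is $r_X$. Hence there are three distinct points whose denominators are at least $(3,4,5)$, $(3,4,7)$, $(2,3,11)$, $(3,4,5)$ for No.1--No.4 respectively. This gives $v\geq\frac5{66}$, a contradiction.
\end{proof}

\begin{prop}\label{P0}
Assume that $P_1=0$. For a non-special pencil the following hold.
\begin{itemize}
\item[(i)] If $P_2,P_3>0$, then $6$ is not vertical.
\item[(ii)] For No.7--No.23, the integers $8$ and $9$ are not both vertical.
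\item[(iii)] For No.6, the integers $10$ and $12$ are not both vertical.
\item[(iv)] If $P_2>0=P_3$, then $10$ is not vertical.
\item[(v)] For No.2--No.5, neither $12$ nor $17$ is vertical.
\item[(vi)] For No.1, none of $15,\dots,19$ is vertical.
\end{itemize}
\end{prop}

\begin{proof}
Let $y$ be admissible of degree $d$, and let $\Delta=\Delta_y$ have $n$ non-integral coefficients. Since $\deg\ru\Delta\leq d$, we have
\begin{equation}\label{round}
\deg\rd{i\Delta}\leq\deg\rd{(i-1)\Delta}+d,\qquad n\leq2d-\deg\rd{2\Delta},\qquad\deg\rd{2i\Delta}\leq2\deg\rd{i\Delta}+n.
\end{equation}
In each case we assume the contrary and combine \eqref{round} with \eqref{floor}. Each section $y$ below is admissible, because a power of $[y]$ equals some $[x_j]$.

(i), (ii). In (i) we have $[x_2]^3=[x_3]^2$, and we take $y=x_3/x_2$. In (ii) we have $[x_3][x_5]=[x_4]^2$ and $[x_3]^3=[x_4][x_5]$, and we take $y=x_4/x_3$. In both cases $d=1$, the integer $6$ is vertical and $[x_6]=[y]^6$. So $P_6\leq P_5+1$. But \eqref{CC} gives $P_6-P_5\geq P_3+P_4-P_2\geq3P_3-1\geq2$.

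(iii). Here $[x_5]^2=[x_4][x_6]$ and $[x_6]^2=[x_4]^3$. For $y=x_5/x_4$ we get $[x_8]=[y]^8$. So $P_8\leq P_7+1$, contrary to Table \ref{T1}.

(iv). If $P_5>0$, then $[x_5]^2=[x_2]^5$, and $y=x_5/x_2^2$ has $[y]^2=[x_2]$. Then $\deg\rd{2\Delta}=0$ and $\deg\rd{3\Delta}\leq-1$. So $n\leq2$ and $P_6\leq1$, contrary to Theorem \ref{known}(ii). If $P_5=0$, then $B=B_*$, and we take $y=x_2$. Now $\Delta\geq0$ and $\rd{2\Delta}=0$, so $n=\deg\ru\Delta\leq2$. This gives $P_8\leq3$, whereas $P_8=4$.

(v), (vi). Suppose that $12$ is vertical for one of No.2--No.5. Then $y=x_6/x_4$ has $d=2$, $[y]^2=[x_4]$ and $[y]^3=[x_6]$. So $\deg\rd{2\Delta}=\deg\rd{3\Delta}=0$, and $4\leq P_{12}-1\leq n\leq4$. Thus $B$ is No.2, and $\Delta=\ru\Delta-\sum_{i=1}^4\theta_ip_i$ with $\deg\ru\Delta=2$, $\ru{2\theta_i}=1$ and $\ru{6\theta_i}=2\ru{3\theta_i}-1$. Hence $\theta_i\in(0,\frac16]\cup(\frac13,\frac12]$, and so $\ru{4\theta_i}=\ru{3\theta_i}$. This gives $P_8=3$, whereas $P_8=2$.

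Finally, $\omega\leq\frac12$ for No.1--No.4 by Lemma \ref{degree}, and $\omega\leq r_Xv=1$ for No.5. So $P_{17}>1+17\omega$ in all these cases. For No.1 we have $(P_{15},\dots,P_{19})=(11,13,15,18,20)$, so $P_m>1+m\omega$ for these $m$.
\end{proof}

\begin{remark}\label{P0special}
Assume that $P_1=0$ and that the pencil is special. For No.1--No.5 and for $B_*$ we have $P_{10}\geq3$, so $10$ is not vertical by Theorem \ref{special}. In all other cases $P_4,P_5>0$ and $P_6\geq2$. Then $P_{12}\geq3$, so $12$ is not vertical.
\end{remark}

\begin{proof}[Proof of Theorem \ref{nonpencil}]
Suppose that $m$ is vertical for some pencil. Then so is every $j<m$ with $P_j,P_{m-j}>0$.

Let $P_1>0$ and $m\geq9$. Then $9$ is vertical. By Lemma \ref{linear} and Proposition \ref{L6} the pencil is special, so $P_9=2$ by Theorem \ref{special}. Let $j$ be minimal with $P_j=2$. As $P_{2j}\geq3$, we have $j\geq5$. Then $(\mathrm L_9)$ holds with $\theta=1/j$, a contradiction.

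Let $P_1=0$ and $m\geq16$. Then $6$, $8$, $9$ and $10$ are vertical. So is $12$, unless $m=16$ and $P_4=0$, or $m=17$ and $P_5=0$. For No.1 and $m\geq20$, the integer $15$ is vertical. In every case this contradicts Proposition \ref{P0} or Remark \ref{P0special}.
\end{proof}

\section{\bf Nine anti-canonical rings}\label{nine}

The nine starred baskets, together with their volumes, are those of the following families in \cite[Lists 16.6 and 16.7]{IF}. By \eqref{RR}, the Hilbert series of $R$ is then $h(z)/\big((1-z)\prod_{i=1}^3(1-z^{d_i})\big)$.
$${\small\begin{array}{l|l|c|c|c}
&B&1/v&(d_1,d_2,d_3)&h(z)\\ \hline
X_{44}&(1,2),(2,5),(3,13)&130&(4,5,13)&1+z^{22}\\
X_{48}&(3,8),2\times(1,3),(1,5)&120&(3,5,16)&1+z^{24}\\
X_{50}&(1,2),(2,5),(2,7),(1,8)&280&(7,8,10)&1+z^{25}\\
X_{54}&(1,2),(2,5),(1,4),(2,9)&180&(4,5,18)&1+z^{27}\\
X_{66}&(1,2),(2,5),(1,3),(2,11)&330&(5,6,22)&1+z^{33}\\
X_{36}&(3,7),(1,3),(1,4),(1,8)&168&(7,8,9)&1+z^{12}+z^{24}\\
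X_{40}&2\times(2,5),(1,4),(1,7)&140&(5,7,8)&1+z^{20}\\
X_{18,30}&2\times(1,2),2\times(1,3),(1,5),(1,8)&120&(6,8,10)&(1+z^9)(1+z^{15})\\
X_{24,30}&(1,2),(2,5),(1,3),(1,4),(1,9)&180&(8,9,10)&(1+z^{12})(1+z^{15})
\end{array}}$$
In each row $v=1/r_X$, and all local indices are prime powers. The proof below counts orders of local sections along a rational curve, in the manner of Mori \cite{Mo}.

\begin{thm}\label{free}
In these nine cases $R$ is a free module of finite rank over a polynomial subring with generators of degrees $1,d_1,d_2,d_3$.
\end{thm}

\begin{proof}
Take $0\neq y_0\in R_1$. Its divisor on $V$ has the least possible degree $1/r_X$, so it is prime and $R/(y_0)$ is a domain. Take $y_1\in R_{d_1}\setminus(y_0)$, and put $A=R/(y_0,y_1)$. This is a Gorenstein ring of dimension $2$, with $\omega_A\cong A(d_1)$ and $A_i=0$ for $0<i\leq d_1$. The curve $\Proj A$ has degree $d_1v$.

{\bf Step 1.} Let $\mathfrak p$ be a minimal prime of $A$, let $\Gamma=\Proj A/\mathfrak p$, and let $\delta$ be the degree of $\Gamma$. By local duality, $H^1(\OO_\Gamma(j))$ is dual to $(0:_A\mathfrak p)_{d_1-j}$. This is zero for $j=0$, so $\Gamma\cong\bP^1$. If $\mathfrak p\neq0$, it is zero for all $j\geq0$.

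Over the generic point of $\Gamma$, the morphism $X\to V$ is an isomorphism or the minimal resolution of a Du Val singularity. So by Tsen's theorem it has a section over $\Gamma$, and we regard $\Gamma$ as a curve in $X$ too. For $p\in\Gamma$ let $o_p(j)\geq0$ be the least order at $p$ of the restriction to $\Gamma$ of a local section of $\OO_V(-jK_V)$. This is a rational number. Its denominator divides the index of $X$ at $p$, and $o_p(j)\equiv j\,o_p(1)\bmod\bZ$. The line bundle $\OO_\Gamma(j)$ has degree $j\delta-\sum_po_p(j)$. Consequently:
\begin{itemize}
\item[(a)] for each prime $\ell$, the sum of $o_p(j)$ over the points of index $\ell^i$, $i\geq1$, is congruent to the $\ell$-primary part of $j\delta\in\bQ/\bZ$;
\item[(b)] if $\mathfrak p\neq0$, then $\sum_po_p(j)\leq j\delta+1$ for all $j\geq0$.
\end{itemize}

{\bf Step 2.} We show that $A$ is a domain. Otherwise the cycle of $\Proj A$ is a sum of at least two curves, whose degrees are multiples of $v$. So we can choose $\Gamma$ with $\delta=dv$, where $d\leq d_1/2$ if $d_1\neq7$, and $d\in\{1,2,4\}$ if $d_1=7$. In all cases $\delta=1/n$ for an integer $n$.

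Let $n=q_1\cdots q_k$ be the factorization into coprime prime powers. Unless $n\in\{65,40,45\}$, we have $k\geq3$ and $j=n(k-2-\sum1/q_i)>0$. For this $j$, (a) gives $\sum o_p(j)\geq\sum(1-1/q_i)=j\delta+2$. This contradicts (b).

The values $n=65,40,45$ occur only for $X_{44}$, $X_{18,30}$, $X_{24,30}$ respectively. By (a), $\Gamma$ passes through the unique point $p\in X$ of index $13$, $5$, $5$ respectively. It is a cyclic quotient point, and (a) determines the orders along $\Gamma$ of its three coordinates modulo $\bZ$:
$${\small\begin{array}{c|c|c|c|c|c}
n&p&\text{orders mod }\bZ&j&o_p(j)\bmod\bZ&\sum_{q\neq p}o_q(j)\bmod\bZ\\ \hline
65&\frac1{13}(1,4,9)&8/13,\ 6/13,\ 7/13&2&3/13&4/5\\
40&\frac15(1,1,4)&2/5,\ 2/5,\ 3/5&3&1/5&7/8\\
45&\frac15(1,2,3)&4/5,\ 3/5,\ 2/5&4&1/5&8/9
\end{array}}$$
A local section of $jL$ vanishes at the origin of the cover, so $o_p(j)$ is at least the order of some coordinate. Hence $o_p(j)>1$. In each row this gives $\sum_qo_q(j)\geq j\delta+2$, again contradicting (b).

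{\bf Step 3.} Now $\Gamma=\Proj A$. Take nonzero $y_2\in A_{d_2}$ and $y_3\in A_{d_3}$. Their divisors on $\Gamma$ have degrees $d_1d_2v$ and $d_1d_3v$. In the nine cases these are
$$\textstyle(\frac2{13},\frac25),\ (\frac18,\frac25),\ (\frac15,\frac14),\ (\frac19,\frac25),\ (\frac1{11},\frac13),\ (\frac13,\frac38),\ (\frac14,\frac27),\ (\frac25,\frac12),\ (\frac25,\frac49).$$
Each degree is less than $1$, and its denominator is a power of one prime $\ell$. As in (a), the divisor is then supported at points whose index is a positive power of $\ell$. The two primes differ, so $y_2$ and $y_3$ have no common zero on $\Gamma$. Thus $y_0,y_1$ and lifts of $y_2,y_3$ form a system of parameters of the Cohen--Macaulay ring $R$.
\end{proof}

\begin{cor}\label{starred}
In the first five cases $X$ is of type $X_{2e}$, with $e=22,24,25,27,33$ respectively. Moreover $\varphi_{-m}$ is generically finite if and only if $m\geq d_3$, and birational if and only if $m\geq e$. In the last four cases $\varphi_{-m}$ is birational for all $m\geq20$.
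\end{cor}

\begin{proof}
The degrees of a homogeneous basis of $R$ over $\bC[y_0,\dots,y_3]$ are the exponents of $h(z)$, and $V\to\bP(1,d_1,d_2,d_3)$ has degree $h(1)$. This gives the assertions for $h=1+z^e$. In the last four cases more than half of the basis elements have degree at most $20$. So they generate the field extension.
\end{proof}

\section{\bf Birationality}\label{birat}

\subsection{Reduction to a curve}
Let $m_0\leq8$ be minimal with $P_{m_0}\geq2$. If $|m_0L|$ is composed with a pencil, let $f$ be that pencil. Otherwise let $f$ be given by a general sub-pencil of $|m_0L|$. In both cases $f$ is a ratio of two elements of $R_{m_0}$. Let $m_1\geq m_0$ be the least non-vertical integer with $P_{m_1}>0$. Choose a ratio $w\notin\bC(f)$ of two elements of $R_{m_1}$.

Put $\mu_0=\frac{10}3$ if $P_2=0$, $B$ is No.1 and $m_1>10$. In this case the moving part of $|10L|$ is $|3S|$. Put $\mu_0=m_0$ in all other cases. Theorem \ref{nonpencil}, Proposition \ref{P0} and Remark \ref{P0special} give
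\begin{equation}\label{bounds}
m_1\leq15,\qquad\mu_0+m_1\leq20,\qquad\text{and}\quad\mu_0+m_1\leq18\ \text{ if $f$ is special.}
\end{equation}

Take a resolution $\pi\colon Y\to X$ on which $f$ and $w$ are morphisms. From now on $S$ and $M$ denote general fibers of $f$ and $w$ on $Y$. We have $\mu_0L\sim_\bQ S+G_0$ and $m_1L\sim_\bQ M+G_1$ with fixed effective $\bQ$-divisors $G_0,G_1$. We may assume that these and the exceptional divisors have simple normal crossing support. Let $C$ be a component of the smooth curve $S\cap M$. Put $g=g(C)$ and $\zeta=L\cdot C>0$. The normal bundle of $C$ is trivial, so
\begin{equation}\label{zeta}
\zeta=2-2g+\sum_Ea(E)\,(E\cdot C),
\end{equation}
where $E$ runs over the exceptional divisors and $a(E)>0$ is the discrepancy. In particular, $\zeta\geq2$ if $g=0$. Recall that $H^0(Y,K_Y+\ru{(m+1)L})=R_m$ \cite[Section 5.1]{CJ}.

\begin{lem}\label{reduce}
If $m\geq21$ and $\varphi_{-m}$ is birational on $C$, then $\varphi_{-m}$ is birational.
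\end{lem}

\begin{proof}
Since $m-m_1\geq6$, both $f$ and $w$ are ratios of elements of $R_m$. So it suffices to separate the components $C_i$ of $S\cap M$. Put $Q=(m+1)L-G_0-G_1$. Then $Q-S-M\equiv(m+1-\mu_0-m_1)L$. Kawamata--Viehweg vanishing on $Y$ and on $S$ gives a surjection
$$H^0(Y,K_Y+\ru Q)\longrightarrow\bigoplus_iH^0(C_i,K_{C_i}+D_i),\qquad\deg D_i\geq2\zeta.$$
Each summand is nonzero, and the left side is a subspace of $R_m$.
\end{proof}

\subsection{A numerical criterion}

\begin{thm}\label{key}
Suppose that $\varphi_{-m}$ is not birational for some $m\geq21$. Then there are real numbers $a_1,a_2,a_3$ such that
\begin{itemize}
\item[(i)] $a_1+a_2+2a_3=22$;
\item[(ii)] $a_1\leq\mu_0$, $a_2\leq m_1$ and $a_3\leq\min\{\frac1\zeta,\frac{22}{2g+1}\}$;
\item[(iii)] if $a_1,a_2,a_3>0$, then $a_1a_2a_3\leq1/v$;
\item[(iv)] if $a_2,a_3>0$, then $a_2a_3\leq1/(L^2\cdot S)$.
\end{itemize}
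\end{thm}

\begin{proof}
{\bf Step 1.} For $\Theta\in\pi^*|kL|$ put $t_1=\mult_S\Theta$ and $t_2=\mult_C\big((\Theta-t_1S)|_S\big)$. For each pair $(t_1,t_2)$ that occurs, the divisors $\big((\Theta-t_1S)|_S-t_2C\big)|_C$ form a linear system on $C$, up to a fixed $\bQ$-divisor. Let $\Lambda_k\subset\bZ^3_{\geq0}$ be the set of all $(t_1,t_2,t_3)$ such that $(t_1,t_2)$ occurs and $t_3$ is at most the degree of the moving part of this system. We have $\Lambda_k+\Lambda_{k'}\subset\Lambda_{k+k'}$, and intersecting with $L$ shows that $\bigcup_k\Lambda_k/k$ is bounded. So its closure $O$ is compact and convex. Every rational interior point of $O$ lies in $\Lambda_k/k$ for all sufficiently divisible $k$.

The dimension of a linear system on a curve is at most the degree of its moving part. Hence $P_k\leq\#\Lambda_k$, and the image of $R_k$ on $S$ has dimension at most $\#(\Lambda_k\cap\{t_1=0\})$. As $L$ is semi-ample and $S$ maps birationally into $V$, it follows that
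\begin{equation}\label{vol}
\operatorname{vol}(O)\geq v/6,\qquad\operatorname{area}(O\cap\{t_1=0\})\geq(L^2\cdot S)/2.
\end{equation}
Moreover, $O$ contains the origin and the points
\begin{equation}\label{points}
(1/\mu_0,0,0),\qquad(0,1/m_1,0),\qquad(0,0,\zeta).
\end{equation}
Let $H=\inf\{\lambda>0\mid(1,1,2)\in\lambda O\}$. By convexity, $(1,1,2)$ is an interior point of $\lambda O$ for every $\lambda>H$.

{\bf Step 2.} We claim that, if $k+1>H$, then the restriction of $R_k$ to $C$ contains a complete system $|K_C+D|$ with $\deg D\geq3$.

Write $L\sim_\bQ A+G$ with $A$ ample and $G\geq0$. As $C$ is general, it is not contained in $G$. Choose a rational $\varepsilon>0$ with $\lambda=k+1-\varepsilon>H$. Then choose a rational $\delta\in(0,1)$ such that $\varepsilon A|_S-\delta C$ is ample and $(1,1-\delta,2)$ is interior to $\lambda O$. By Step 1 there is an effective $\bQ$-divisor
$$S+\Theta_1\sim_\bQ\lambda L,\qquad\Theta_1|_S=(1-\delta)C+\Theta_2,$$
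where $S\not\subset\Theta_1$, $C\not\subset\Theta_2$, and the following holds for some $n\geq2$: the divisor $\Theta_2|_C$ is a fixed divisor plus $\frac1n$ times a general member of a free system of degree at least $2n$. Put
$$\Xi=\Theta_1+\varepsilon G+\ru{(k+1)L}-(k+1)L,\qquad\Xi|_S=(1-\delta)C+\Xi'.$$
The fractional part of $\Xi'|_C$ has degree at least $2$. The divisor $W=K_Y+\ru{(k+1)L}$ satisfies
$$W\equiv K_Y+S+\Xi+\varepsilon A,\qquad W|_S\equiv K_S+C+\Xi'+(\varepsilon A|_S-\delta C).$$

We apply Nadel vanishing twice to the restriction sequence for multiplier ideals \cite[proof of Theorem 9.5.1]{Laz}. First, sections of $\OO_C(W)\otimes\cJ(\Xi'|_C)$ lift to sections of $\OO_S(W)$ lying in the adjoint ideal of $(S,C+\Xi')$ along $C$. This ideal is contained in $\cJ((1-\delta)C+\Xi')=\cJ(\Xi|_S)$. Second, sections of $\OO_S(W)\otimes\cJ(\Xi|_S)$ lift to $Y$. Finally, $\OO_C(W)\otimes\cJ(\Xi'|_C)=\OO_C(K_C+D)$ with $\deg D\geq2+\varepsilon(A\cdot C)$. This proves the claim.

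{\bf Step 3.} The system $|K_C+D|$ is very ample. So Lemma \ref{reduce} gives $H\geq m+1\geq22$. Taking $k=\rd H$ in Step 2, we also get $H\zeta\geq2g+1$.

The point $(1,1,2)/H$ lies on the boundary of $O$, and its smaller positive multiples are interior. So $O$ lies in a half-space $\sum a_i't_i\leq1$ with $a_1'+a_2'+2a_3'=H$. Put $a_i=22a_i'/H$. Then (i) holds, and (ii) follows from \eqref{points} and $H\zeta\geq2g+1$. Since $O\subset\{t_i\geq0,\ \sum a_it_i\leq1\}$, statements (iii) and (iv) follow from \eqref{vol}.
\end{proof}

By (ii) and \eqref{zeta} we always have $a_3\leq\frac{22}3$. If $a_3>5$, then $g=1$ and $\zeta<\frac15$.

\subsection{Elliptic curves of small degree}
On $X_{48}$, $X_{54}$ and $X_{66}$, one weighted blow-up turns the curves $C$ into the fibers of an elliptic fibration (cf. \cite{CPR}). The next proposition is a partial converse. For a pair $(b,r)$ with $r\geq6$, standing for $\frac1r(\alpha,-\alpha,1)$ with $\alpha<r/2$, put
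$$\lambda_j(b,r)=\frac{j}{r\alpha(r-j\alpha)}\qquad(j=1,2).$$

\begin{prop}\label{elliptic}
Assume that $g=1$ and $\zeta<\frac15$. Assume that all indices in $B$ are at most $15$, and that $r+r'\leq20$ for any two members of $B$ with indices $r,r'\geq6$. Then there are $(b,r)\in B$ and $j\in\{1,2\}$ with
$$\zeta=j/r\qquad\text{and}\qquad v\leq\lambda_j(b,r).$$
Suppose that equality holds and that $(b,r)$ occurs only once in $B$. Then $P_1>0$. If moreover $j=1$, then $m_0\leq\alpha$ and $m_1\leq r-\alpha$.
\end{prop}

\begin{proof}
{\bf Step 1.} By \eqref{zeta}, each exceptional divisor meeting $C$ has discrepancy less than $\frac15$. So it lies over a point of index $r\geq6$. By the classification of terminal singularities \cite[Section 6]{YPG}, such a point is
$$\{xy=\psi(z^r,u)\}\big/\tfrac1r(\alpha,-\alpha,1,0).$$
It contributes copies of $(b,r)$ to $B$, and exactly one copy if and only if it is a cyclic quotient point. Over a cyclic quotient point there is exactly one divisor of discrepancy $i/r$ for each $0<i<r$, and it is toric \cite[5.7]{YPG}. Two different divisors meeting $C$ would therefore give $\zeta\geq\frac3r$ or $\zeta\geq\frac1r+\frac1{r'}$, and both are excluded. So a single exceptional divisor $E$ meets $C$. Write $a(E)=i/r$. Then $\zeta=j/r$ with $j=i(E\cdot C)\leq2$.

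Extend $\ord_E$ to a $\bQ$-valued valuation $\nu$ on the semi-invariant functions. The local generator of the canonical sheaf of the cover has weight $1$, so $\nu(z)\equiv i/r\bmod\bZ$. Hence
$$\nu(x)\geq i\alpha/r,\qquad\nu(y)\geq1-i\alpha/r,\qquad\nu(z)\geq i/r,\qquad\nu(u)\geq1.$$
Assign these lower bounds as degrees to the variables. Every effective divisor on $Y$ has non-negative degree on $C$. So each nonzero $h\in R_k$ satisfies $\nu(h)(E\cdot C)\leq k\zeta$, that is, $\nu(h)\leq ki/r$. Expand $h$ in monomials not divisible by $xy$. We find that $R_k$ injects into the span of those monomials that have weight $k\bmod r$ and degree at most $ki/r$. Their number is $\lambda_ik^3/6+O(k^2)$. Thus $v\leq\lambda_i\leq\lambda_j$.

{\bf Step 2.} Assume that $v=\lambda_j$ and that the point is a cyclic quotient. As $\lambda_1<\lambda_2$, we have $i=j$ and $E\cdot C=1$. Let $Y_1\to X$ be the weighted blow-up extracting $E$, and put $D=-K_{Y_1}=L-\frac jrE$. Then $Y_1$ is $\bQ$-factorial and $D|_E$ is ample. We claim that $D$ is nef.

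Suppose that $D\cdot\Gamma<0$ for a curve $\Gamma$. Then $\Gamma\not\subset E$, and $\Gamma$ meets $E$ at some point $p$. There is $\kappa>0$ such that $\mult_\Gamma\Theta\geq-\kappa(\Theta\cdot\Gamma)$ for all effective $\Theta$. To see this, intersect the pull-back of $\Theta$ with a general very ample curve in the exceptional divisor of the blow-up of $\Gamma$. So there is $\eta>0$ with the following property: if $h\in R_k$ and $\nu(h)\geq k(j/r-\eta)$, then the strict transform of $\dv(h)$ has multiplicity at least $\eta k$ along $\Gamma$. The leading form of such an $h$ vanishes to order at least $\eta k$ at $p\in E$. For each of these values of $\nu(h)$, the number of conditions imposed on the leading form is at least a fixed positive multiple of $k^2$. So the count in Step 1 drops by a positive multiple of $k^3$. This contradicts $v=\lambda_j$.

{\bf Step 3.} Since $E\cdot C=1$, the curves $C$ are the general fibers of a rational map $\rho\colon Y_1\dashrightarrow E$ which is the identity on $E$. Take an equidimensional birational model $Y_2\to E_2$ of $\rho$, where $Y_2$ is normal and dominates $Y_1$, and $E_2$ is smooth and dominates $E$. The generic fiber has genus one, so $D$ is trivial on it. As $D$ is nef, Zariski's lemma shows that its pull-back to $Y_2$ is $\bQ$-linearly equivalent to the pull-back of a $\bQ$-divisor on $E_2$. Restriction to the strict transform of $E$ identifies this divisor with the pull-back of the ample divisor $D|_E$. Hence $\rho$ is a morphism and $D\sim_\bQ\rho^*(D|_E)$.

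Let $h$ be a local function of weight $k$ with $\nu(h)=kj/r$. It is a section of $kD$ near $E$ which does not vanish on $E$. There is a rational section $\tilde h$ of $kD$, without zeros or poles on the generic fiber of $\rho$, such that $\tilde h|_E=h|_E$. By Zariski's lemma, $\dv(\tilde h)=\rho^*\Delta+G$, where $\rho$ contracts the components of $G$ to points. These components are disjoint from $E$, because $E$ is $\bQ$-Cartier and $\rho|_E$ is injective. Thus $\Delta=\dv(h)|_E\geq0$. Also $L=D+\frac jrE$ is numerically trivial on the components of $G$, so they are contracted on $V$. Therefore $\tilde h\in R_k$.

Taking $h=z$ gives $P_1>0$. If $j=1$, then $z,x,y$ give elements of $R$ of degrees $1,\alpha,r-\alpha$. They are algebraically independent, since they restrict to the coordinates of $E=\bP(1,\alpha,r-\alpha)$. So $m_0\leq\alpha$ and $m_1\leq r-\alpha$.
\end{proof}

We record the values that we need. Every other pair with $r\geq6$ has $1/\lambda_1\geq126$.
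$${\small\begin{array}{c|cccc}
(b,r)&(1,r)&(2,7)&(3,7)&(3,8)\\ \hline
1/\lambda_1&r(r-1)&84&70&120
\end{array}}$$
$${\small\begin{array}{c|ccccccc}
(b,r)&(1,11)&(3,11)&(4,11)&(5,11)&(5,13)&(6,13)&(5,14)\\ \hline
1/\lambda_2&99/2&66&165/2&77&195/2&117&168
\end{array}}$$
The hypothesis on the indices in Proposition \ref{elliptic} holds for all baskets in Tables \ref{T2} and \ref{T3}, in Theorem \ref{known}(iii), and in Lemma \ref{classb}.

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
If $X$ is of type $X_{2e}$, then $R$ has the Hilbert series of $X_{2e}$. Proposition \ref{small}, together with \eqref{CC}, shows that $B$ is the corresponding starred basket. By Corollary \ref{starred}, it therefore suffices to prove that $\varphi_{-m}$ is birational for $m\geq21$ outside the nine cases of Section \ref{nine}.

Suppose not, and take $a_1,a_2,a_3$ as in Theorem \ref{key}. If $f$ is special, then $\zeta\geq1$ by Lemmas \ref{big} and \ref{surface}, and \eqref{bounds} gives $a_1+a_2+2a_3\leq20$. So $f$ is not special.

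On a polygon in the positive octant, the function $a_1a_2a_3$ attains its minimum at a vertex, because its logarithm is concave. In the plane $a_1+a_2+2a_3=22$ this gives the following consequences of Theorem \ref{key}(iii).
$${\small\begin{array}{c|l|l|c}
&\text{Region}&\text{A minimizing vertex}&1/v\geq\\ \hline
\rm(R1)&a_1,a_2\leq6,\ a_3\leq22/3&(4/3,\,6,\,22/3)&176/3\\
\rm(R2)&a_1,a_2\leq6,\ a_3\leq6&(4,6,6)&144\\
\rm(R3)&a_1\leq8,\ a_2\leq9,\ a_3\leq5&(3,9,5)&135\\
\rm(R4)&2\leq a_1\leq8,\ a_2\leq12,\ a_3\leq5&(2,12,4)&96\\
\rm(R5)&2\leq a_1\leq10/3,\ a_2\leq15,\ a_3\leq5&(2,\,15,\,5/2)&75
\end{array}}$$

{\bf Case 1.} $P_1>0$.

Here $m_1\leq9$. If $m_1\geq7$, then $B$ is in Table \ref{T2} by Lemma \ref{linear} and Proposition \ref{L6}. If $m_1\leq6$, then (R1) gives $v<\frac1{58}$, and $m_0+m_1\geq a_1+a_2>7$. So $P_1=1$, and either $m_1\geq5$ or $m_0=m_1=4$. Then Proposition \ref{small} applies. This leaves two subcases.

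{\bf Subcase 1-1.} $B$ is an unstarred basket of Table \ref{T2}.

Then $v\geq\frac1{72}$, so $a_3>5$ by (R3), and Proposition \ref{elliptic} applies. If $t>t_0$, then $v\geq\frac1{60}$ and $v>\frac1{t-1}-\frac1t=\lambda_1(1,t)$. For $t=11$ we also have $v\geq\frac{17}{660}>\lambda_2(1,11)$. So no pair satisfies the inequality of Proposition \ref{elliptic}. If $t=t_0$, then $(t,v)=(9,\frac1{72})$ or $(8,\frac1{56})$. The only possible pair is $(1,t)$ with $j=1$, and equality holds. This gives $m_0=1$, contrary to $P_1=1$.

{\bf Subcase 1-2.} $B$ is an unstarred basket of Table \ref{T3}, and $m_1\leq6$.

Then $v\geq\frac1{120}$, so $a_3>6$ by (R2). Proposition \ref{elliptic} applies with $j/r<\frac16$. By inspection, $v\leq\lambda_j$ holds only for $j=1$ and in the following cases, each time with equality: $(3,7)$ with $v=\frac1{70}$; $(2,7)$ with $v=\frac1{84}$; and $(3,8)$ with $B=\{(1,2),(3,8),(1,5),(1,6)\}$. The first two give $m_0+m_1\leq7$, which we have excluded. The last gives $m_0\leq3$, whereas this basket has $P_3=1$.

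{\bf Case 2.} $P_1=0$ and $P_2,P_3>0$.

Here $m_1\leq6$ by Proposition \ref{P0}(i), so $v<\frac1{58}$ by (R1). But $l\geq0$ gives $P_4\geq2$, so $v\geq\frac1{30}$ by Theorem \ref{known}(ii).

{\bf Case 3.} $P_1=0$ and $P_2P_3=0$.

Theorem \ref{known} and Lemma \ref{classb} show that $v\geq\frac1{84}$. They also show that $v\geq\lambda_j(b,r)$ whenever $(b,r)\in B$, $j\in\{1,2\}$ and $j/r<\frac15$. Equality is possible only for $(1,6)$, $(1,7)$ or $(3,7)$ in Lemma \ref{classb}, for $(2,7)$ in No.2, and for $(3,11)$ in No.3. In each of these cases the pair occurs once. So $a_3>5$ would give $P_1>0$ by Proposition \ref{elliptic}. Hence $a_3\leq5$.

By Proposition \ref{P0} we have $m_1\leq12$, or else $B$ is No.1, $\mu_0=\frac{10}3$ and $m_1\leq15$. If $a_1\geq2$, then (R4) contradicts $v\geq\frac1{84}$ in the first case, and (R5) contradicts $v=\frac1{60}$ in the second. So $a_1<2$. It follows that
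$$a_2>10\qquad\text{and}\qquad a_2a_3>a_2(20-a_2)/2.$$
In particular $m_1>10$, so $B$ is one of No.1--No.6 by Proposition \ref{P0}. For No.2--No.6 we have $a_2\leq12$, hence $a_2a_3>48$. But $L^2\cdot S\geq\frac1{42}$, by Lemma \ref{degree} and because $r_X=42$ for No.5. For No.1 we have $a_2\leq15$, hence $a_2a_3>37$, while $L^2\cdot S\geq\frac1{30}$. Both contradict Theorem \ref{key}(iv).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Both statements follow from Theorem \ref{main} and Corollary \ref{starred}. The map $\varphi_{-26}$ is not birational on $X_{54}$, and $\varphi_{-21}$ is not generically finite on $X_{66}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} C. Araujo, S. Druel, {\it On Fano foliations}, Adv. Math. {\bf 238} (2013), 70--118.

\bibitem{CC} J. A. Chen, M. Chen, {\it An optimal boundedness on weak $\bQ$-Fano $3$-folds}, Adv. Math. {\bf 219} (2008), 2086--2104.

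\bibitem{C} M. Chen, {\it On anti-pluricanonical systems of $\bQ$-Fano $3$-folds}, Sci. China Math. {\bf 54} (2011), 1547--1560.

\bibitem{CJ} M. Chen, C. Jiang, {\it On the anti-canonical geometry of $\bQ$-Fano threefolds}, J. Differential Geom. {\bf 104} (2016), 59--109; arXiv:1408.6349.

\bibitem{CJ2} M. Chen, C. Jiang, {\it On the anti-canonical geometry of weak $\bQ$-Fano threefolds, II}, Ann. Inst. Fourier {\bf 70} (2020); arXiv:1708.04954.

\bibitem{CPR} A. Corti, A. Pukhlikov, M. Reid, {\it Fano $3$-fold hypersurfaces}, in: Explicit birational geometry of $3$-folds, Cambridge Univ. Press, 2000, 175--258.

\bibitem{IF} A. R. Iano-Fletcher, {\it Working with weighted complete intersections}, in: Explicit birational geometry of $3$-folds, Cambridge Univ. Press, 2000, 101--173.

\bibitem{J} C. Jiang, {\it Characterizing terminal Fano threefolds with the smallest anti-canonical volume, II}, in: Higher dimensional algebraic geometry, Cambridge Univ. Press; arXiv:2207.03832.

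\bibitem{JZ} C. Jiang, Y. Zou, {\it On the anti-canonical geometry of weak $\bQ$-Fano threefolds, III}, Nagoya Math. J., published online 2023; arXiv:2201.11814.

\bibitem{Ko} J. Koll\'ar, {\it Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem{KMMT} J. Koll\'ar, Y. Miyaoka, S. Mori, H. Takagi, {\it Boundedness of canonical $\bQ$-Fano $3$-folds}, Proc. Japan Acad. Ser. A {\bf 76} (2000), 73--77.

\bibitem{KM} J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{Laz} R. Lazarsfeld, {\it Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{LM} R. Lazarsfeld, M. Musta\c t\u a, {\it Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 783--835.

\bibitem{Mo} S. Mori, {\it Flip theorem and the existence of minimal models for $3$-folds}, J. Amer. Math. Soc. {\bf 1} (1988), 117--253.

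\bibitem{YPG} M. Reid, {\it Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. {\bf 46} (1987), 345--414.

\end{thebibliography}

\end{document}
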